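\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wf}{\mathrm{WF}}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}
\newcommand{\CU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Compactness of the Hecke Operators]{Compactness of the Hecke Operators over Local Fields: the $\PGL_n$ Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

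\begin{abstract}
We prove the compactness conjecture of P. Etingof, E. Frenkel and D. Kazhdan for the Hecke operators on the moduli space of $\PGL_n$-bundles on a curve of genus at least two over a local field of characteristic zero. Over a $p$-adic field we also prove that Hecke-finite distributions have nilpotent wave front sets, so that the eigenfunctions are locally constant on the very stable locus. This second result is suggested by the work of D. Jiang, Z. Li and G. Xi on the Ginzburg-Rallis model, with the Hecke algebra in place of the Bernstein center.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The analytic Langlands correspondence replaces the finite field in the theory of unramified automorphic forms by a local field. It was formulated by P. Etingof, E. Frenkel and D. Kazhdan (\cite{EFK1, EFK2}), after earlier proposals of A. Braverman and D. Kazhdan, M. Kontsevich, R. Langlands and J. Teschner. We refer to \cite{BK} for a survey. Its automorphic side is the joint spectrum of a family of integral operators, and the theory rests on the conjecture that these operators are compact.

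Let $F$ be a local field of characteristic zero, and let $C$ be a smooth projective geometrically connected curve over $F$ of genus $g\geq 2$. Let $\Bun$ be the stack of $\PGL_n$-bundles on $C$, with $n\geq 2$. The stable bundles without nontrivial automorphisms form a smooth variety $M$, which is open and dense in $\Bun$. Denote by $\CH$ the Hilbert space of square-integrable half-densities on $M(F)$. For a closed point $x\in C$ and $1\leq r\leq n-1$, the Hecke operator is
\[
(H_r(x)f)(E)=\int_{E'\subset E}f(E'),
\]
where $E/E'$ is a vector space of dimension $r$ over the residue field of $x$. The measure is recalled in Section \ref{ssec-hecke}. The operators attached to the other coweights of $\PGL_n$ are products of these.

The compactness conjecture (\cite[Conjecture 1.2]{EFK2}) predicts that the Hecke operators are commuting compact normal operators on $\CH$ with no common kernel. The cases in which we know it to have been proved concern curves of genus zero or one with parabolic structures (see \cite{Kon, EFK3, Kly}). Our first result is the following.

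\begin{thm}[Compactness]\label{thm:compact}
With the notation above, the following hold.
\begin{itemize}
\item[(1)] The $H_r(x)$ are commuting compact operators on $\CH$, and $H_r(x)^*=H_{n-r}(x)$.
\item[(2)] The intersection of the kernels of the $H_1(x)$, over all closed points $x$, is zero.
\end{itemize}
Hence $\CH$ is the Hilbert direct sum of finite-dimensional joint eigenspaces.
\end{thm}

For $F=\mathbb C$ this is the full conjecture for $\PGL_n$ without parabolic structures. For other fields, part (2) uses all closed points and not only the rational ones. Some such change is necessary, since $C(F)$ may be empty. We do not treat other groups or parabolic structures.

The next question is the regularity of the eigenfunctions. A cotangent vector to $M$ at $E$ is a Higgs field $\theta\in H^0(C,\ad E\otimes K_C)$. The bundle $E$ is {\bf very stable} if it has no nonzero nilpotent Higgs field, and such bundles are open and dense (\cite{Lau}). Over $\mathbb C$, regularity on the very stable locus comes from the quantum Hitchin system, which is elliptic there. Over a $p$-adic field there are no differential operators.

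Let us recall how D. Jiang, Z. Li and G. Xi (\cite{JLX}) overcame the same obstacle for the Ginzburg-Rallis model. A distribution on a $p$-adic group that is finite under the Bernstein center has nilpotent wave front set (\cite{AGS}). If it is supported on a submanifold, its wave front set contains the conormal spaces (\cite{Aiz}). A conormal vector that the center does not allow therefore excludes the submanifold, and this replaces the Laplace operators of the Archimedean proof. We let the Hecke algebra play the part of the Bernstein center. The Schwartz space $\CS$ and the Hecke-finite distributions in the next statement are defined in Section \ref{sec-prelim}.

\begin{thm}[Nilpotency]\label{thm:wf}
Assume that $F$ is $p$-adic. The wave front set of a Hecke-finite distribution consists of nilpotent Higgs fields. In particular, every joint eigenfunction in $\CH$ is locally constant on the very stable locus, after modification on a null set. Both conclusions also hold for the elements of $\CS$.
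\end{thm}

Conormal vectors also appear in the proof of compactness. The bundles reached from a given one by a chain of Hecke modifications sweep out a subvariety, whose conormal vectors are the Higgs fields that stay regular along the chain. For long chains there are none, so a high power of the Hecke operator spreads mass uniformly.

Two further ingredients are needed because a Hecke modification of a stable bundle can be unstable, and $\Bun$ is neither separated nor of finite type. The first is the inclusion $\CS\subset\CH$. This inclusion, and the regularity of the elements of $\CS$ on the very stable locus, were conjectured in \cite[Section 3]{BK}. For earlier results on them in rank two, see \cite{KP1, KP2} and the references there. The second is that a single element of $\CS$ dominates all the others.

Several of our arguments adapt known ideas. Reading an eigenvalue of a Higgs field from the motion of the Hecke point is the method of \cite{AGKRRV}, where the analogue of Theorem \ref{thm:wf} for sheaves is proved. The contraction of very unstable strata is due to V. Drinfeld and D. Gaitsgory (\cite{DG}). Chains of elementary modifications along a special fiber go back to S. Langton (\cite{Lan}).

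The paper is organized as follows. Section \ref{sec-prelim} collects the facts on half-densities, Hecke operators and wave front sets that we need. In Section \ref{sec-main} we deduce both theorems from five propositions, which are proved in Sections \ref{sec-L2}--\ref{sec-wf}.

\section{Half-densities and Wave Front Sets}\label{sec-prelim}

We write $K$ for canonical bundles and $|\cdot|$ for the normalized absolute value. When $F$ is $p$-adic, a smooth section means a locally constant one. Identities and inequalities between half-densities on $M(F)$ are meant almost everywhere.

A $\PGL_n$-bundle is an Azumaya algebra of degree $n$ on $C$. We write it as $\End(E)$, where $E$ is a vector bundle, twisted by a Brauer class if necessary, and determined up to a line bundle. Then $\ad E$ is the bundle of traceless endomorphisms, the tangent complex of $\Bun$ is $R\Gamma(C,\ad E)[1]$, and $K_\Bun=\det R\Gamma(C,\ad E)$.

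\subsection{Half-densities on the stack}

A {\bf chart} is a smooth morphism $a:X\to\Bun$ from a smooth $F$-variety. Every $F$-point of $\Bun$, and of the other stacks used below, lifts to some chart (\cite[Th\'eor\`eme 6.3]{LMB}). Put
\[
\CL_a=|K_{X/\Bun}|\otimes a^*|K_\Bun|^{1/2}=|K_X|\otimes a^*|K_\Bun|^{-1/2}.
\]
For a Borel section $\varphi\geq0$ of $\CL_a$, integration along the fibers gives a half-density $a_*\varphi$ on $M(F)$, possibly with infinite values. Proposition \ref{prop:L2} will show that it is finite almost everywhere when $\varphi$ is bounded with compact support, so $a_*$ extends by linearity to all such $\varphi$.

Let $\CS$ be the span of the $a_*\varphi$, for all charts $a$ and all smooth compactly supported $\varphi$. It is the image of the Schwartz space of \cite{BK}, and it contains the smooth compactly supported half-densities on $M(F)$.

\begin{lem}\label{lem:transfer}
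Let $a:X\to\Bun$ and $b:Y\to\Bun$ be charts, and let $y\in X(F)$ and $y'\in Y(F)$ define isomorphic bundles. Put $W=X\times_\Bun Y$. There is a smooth compactly supported section $\chi\geq0$ of $|K_{W/X}|$, supported over any prescribed neighborhood of $y'$, such that
\[
a_*\varphi=b_*\varphi',\qquad \varphi'=\int_{W/Y}\chi\varphi,
\]
for all bounded Borel $\varphi$ supported near $y$. The map $\varphi\mapsto\varphi'$ is bounded for the supremum norms and preserves smoothness.

If $a$ lifts to a smooth morphism $X\to\Bun\times S$, with $S$ a smooth variety, the same construction applies fiberwise over $S$. It takes smooth sections to smooth sections on $Y(F)\times S(F)$.
\end{lem}

\begin{proof}
The variety $W$ is smooth over $X$ and over $Y$, and has an $F$-point over $(y,y')$. Choose $\chi$ supported near this point, with integral $1$ on the fibers of $W\to X$ near $y$, and apply Fubini's theorem. In the last case $W\to Y\times S$ is smooth.
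\end{proof}

\subsection{Hecke operators}\label{ssec-hecke}

Let $Z=Z_r(x)$ be the stack of pairs $E'\subset E$ as in the introduction. The projections $p$ and $p'$, to $E$ and to $E'$, are smooth and proper, and their geometric fibers are products of Grassmannians. With $\ell=E'/E(-x)\subset E_x$, the relative tangent spaces are
\[
T_p=\Hom(\ell,E_x/\ell),\qquad T_{p'}=\Hom(E_x/\ell,\ell)\otimes K_{C,x}^{-1}.
\]
A local coordinate at $x$ puts them in duality. Hence $K_Z^2\cong p^*K_\Bun\otimes p'^*K_\Bun$, and
\begin{equation}\label{eq:density}
|K_Z|\cong p^*|K_\Bun|^{1/2}\otimes p'^*|K_\Bun|^{1/2}.
\end{equation}
This defines $H=H_r(x)$ on nonnegative half-densities by integration along the fibers of $p$. The locus where $E$ or $E'$ is outside $M$ is a null set and is discarded. A change of coordinate multiplies $H$ by a positive constant.

Exchanging $p$ and $p'$ gives the transpose $H^t$, which equals $H_{n-r}(x)$. Operators at distinct points commute on nonnegative half-densities, by Tonelli's theorem.

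For a chart $a:X\to\Bun$, put $X_Z=X\times_{\Bun,p'}Z$. The projection $\mathrm{pr}:X_Z\to X$ is proper, and $p$ induces a chart $a_Z:X_Z\to\Bun$. By \eqref{eq:density} we have $\CL_{a_Z}=\mathrm{pr}^*\CL_a$ and
\begin{equation}\label{eq:hecke-chart}
H(a_*\varphi)=(a_Z)_*\mathrm{pr}^*\varphi.
\end{equation}
In particular $H$ preserves $\CS$.

We also let $x$ move. For a finite extension $F'/F$, let $S_{F'}\subset\mathrm{Res}_{F'/F}C$ be the open subvariety of points with distinct conjugates. Its $F$-points are the points of $C(F')$ with residue field $F'$. The stacks $Z_r(x)$ form a family over $S_{F'}$, on which $(p,x)$ and $(p',x)$ are smooth. We normalize $H_r(x)$ locally in $x$ by one fixed coordinate.

\begin{lem}\label{lem:cotangent}
Let $(x,E'\subset E)$ be a point of this family, and let $\theta$ be a Higgs field on $E$.
\begin{itemize}
\item[(1)] The restriction of $p^*\theta$ to the fiber of $(p',x)$ is the block of $\theta(x)$ in $\Hom(\ell,E_x/\ell)\otimes K_{C,x}$. It vanishes if and only if $\theta$ is regular on $E'$.
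\item[(2)] If it vanishes, then $p^*\theta-p'^*\theta$ is the pullback of the covector $\pm\tr(\theta(x)\mid E/E')$ on $S_{F'}$, with a universal sign.
\end{itemize}
The analogue of (1) holds with $E$ and $E'$ exchanged.
\end{lem}

\begin{proof}
We may extend scalars and work at one geometric point, with coordinate $z$. Choose a frame of $E$ on the formal disc in which $E'$ is obtained by multiplying the last $r$ vectors by $z$. Let $\mu$ be the projector onto these vectors.

A tangent vector is given by a Laurent series $u$ in $\ad E$, which changes the gluing, and a velocity $\dot x$. It moves $E$ by the class of $u$, and $E'$ by the class of $u\pm\dot x\mu/z$. The vectors in (1) are those with $\dot x=0$ and $u\in\ad E'$. The pairing with $\theta$ is the residue of $\tr(u\theta)$, which gives both assertions.
\end{proof}

\subsection{Wave front sets}

In this subsection $F$ is $p$-adic, and $\psi_F$ is a nontrivial additive character. Let $T$ be a distribution on an open subset of $F^N$. A pair $(y_0,\eta_0)$ is outside $\wf(T)$ if there is a smooth compactly supported $\rho$, with $\rho(y_0)\neq0$, such that
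\[
T\big(\rho\cdot\psi_F(t\langle\eta,\cdot\rangle)\big)=0
\]
for all $\eta$ in a neighborhood of $\eta_0$ and all $t\in F$ with $|t|$ beyond a fixed bound. This notion is independent of coordinates. If $\wf(T)$ contains no nonzero covector at $y_0$, then $T$ is locally constant near $y_0$ (\cite{Hei}).

By a distribution on $\Bun$ we mean a linear functional $T$ on $\CS$. Its wave front set is that of its restriction to $M(F)$. It is {\bf Hecke-finite} if it lies in a finite-dimensional space stable under composition with all $H_r(x)$. It is {\bf Hecke-smooth} if $x\mapsto T\circ H_r(x)$ is locally constant on $S_{F'}(F)$ for all $r$ and $F'$.

\begin{lem}\label{lem:phase}
Let $a:X\to\Bun$ be a chart, and let $\varphi$ be smooth with compact support. Let $\Phi_\eta$ be an analytic family of $F$-valued functions near $\operatorname{supp}\varphi$, with $\eta$ in a compact set. Suppose that $d\Phi_\eta$ is nonzero on $T_{X/\Bun}$ at every point of $\operatorname{supp}\varphi$. Then $a_*(\varphi\cdot\psi_F(t\Phi_\eta))=0$ for large $|t|$, uniformly in $\eta$.
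\end{lem}

\begin{proof}
Use a partition of unity and Lemma \ref{lem:transfer} with $Y=X$. The relative tangent bundle of $W\to Y$ is $T_{X/\Bun}$, so $\Phi_\eta$ is locally one of the coordinates on the fibers. The fiber integrals therefore vanish for large $|t|$.
\end{proof}

\section{Proof of Theorems \ref{thm:compact} and \ref{thm:wf}}\label{sec-main}

\subsection{Five propositions}

Let $\CU\subset\Bun$ be the substack on which the largest and smallest Harder-Narasimhan slopes differ by at most $(n-1)(2g-2)$. It is open and of finite type, and it contains $M$.

\begin{prop}\label{prop:L2}
Let $a:X\to\Bun$ be a chart. Then $a_*$ maps the bounded Borel sections supported in a given compact set to $\CH$, continuously for the supremum norm. In particular $\CS\subset\CH$.
\end{prop}

\begin{prop}\label{prop:major}
There is a positive half-density $\Psi=a_{0*}\varphi_0\in\CS$, with $\varphi_0\geq0$, that has the following property. Let $a:X\to\Bun$ be a chart, and let $\varphi_j$ be a uniformly bounded sequence of Borel sections of $\CL_a$, supported in one compact set. Then
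\[
|a_*\varphi_j|\leq c_j\Psi
\]
for a bounded sequence $c_j$. If $\varphi_j\to0$ uniformly on compact subsets of $a^{-1}(\CU)(F)$, one can take $c_j\to0$.
\end{prop}

\begin{prop}\label{prop:spread}
Let $H=H_r(x)$. There is an $N\geq1$ such that $B=(HH^t)^N$ has the following property. If $A_j\subset M(F)$ are Borel sets with $\int_{A_j}\Psi^2\to0$, then $B(1_{A_j}\Psi)\leq c_j\Psi$ with $c_j\to0$.
\end{prop}

The last two propositions are used only after the $H_r(x)$ have been shown to be bounded.

\begin{prop}\label{prop:kernel}
If $f\in\CH$ and $H_1(x)f=0$ for all closed points $x$, then $f=0$.
\end{prop}

\begin{prop}\label{prop:wf}
If $F$ is $p$-adic and $T$ is Hecke-smooth, then $\wf(T)$ consists of nilpotent Higgs fields.
\end{prop}

\subsection{The proof of Theorem \ref{thm:compact}}

By \eqref{eq:hecke-chart} and Proposition \ref{prop:major}, there is a constant $c$ with $H\Psi\leq c\Psi$ and $H^t\Psi\leq c\Psi$. The Cauchy-Schwarz inequality on $Z(F)$ gives Schur's bound
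\[
\Big(\int_Z p^*|f_1|\cdot p'^*|f_2|\Big)^2\leq\int|f_1|^2\frac{H\Psi}{\Psi}\cdot\int|f_2|^2\frac{H^t\Psi}{\Psi}\leq c^2\|f_1\|^2\|f_2\|^2.
\]
Hence $H$ is bounded, and its adjoint is $H^t=H_{n-r}(x)$.

Now apply \eqref{eq:hecke-chart} to the family over $S_{F'}$, and use the last part of Lemma \ref{lem:transfer}. This shows that $c$ can be chosen locally uniformly in $x$. With Proposition \ref{prop:L2}, it also shows that
\begin{equation}\label{eq:smooth}
x\mapsto H_r(x)\sigma\ \text{ is a smooth $\CH$-valued function, for every }\sigma\in\CS.
\end{equation}
Since $\CS$ is dense, $H_r(x)$ is strongly continuous in $x$. The operators at distinct points commute, and $S_{F'}(F)$ has no isolated points. So the operators at the same point commute as well.

To prove compactness, let $\nu$ be the finite measure $\Psi^2$, and put $Pu=B(u\Psi)/\Psi$. The operator $P$ is symmetric for $\nu$, preserves positivity, and has $P1$ bounded. Hence it is bounded on $L^1(\nu)$ and on $L^\infty(\nu)$. Moreover,
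\[
\int_A|Pu|\,d\nu\leq\|u\|_1\,\|P1_A\|_\infty .
\]
By Proposition \ref{prop:spread}, the image under $P$ of the unit ball of $L^1(\nu)$ is uniformly integrable. Thus $P$ is weakly compact on $L^1(\nu)$.

The square of a weakly compact operator on $L^1$ is compact (\cite[VI.8]{DS}). An operator that is compact on $L^1$ and bounded on $L^\infty$ is compact on $L^2$ (\cite{Kra}). Since $u\mapsto u\Psi$ identifies $L^2(\nu)$ with $\CH$, the operator $(HH^*)^{2N}$ is compact, and so is $H$. This proves (1).

Part (2) is Proposition \ref{prop:kernel}. The last assertion follows from the spectral theorem for commuting compact normal operators.

\subsection{The proof of Theorem \ref{thm:wf}}

Let $T$ lie in a finite-dimensional Hecke-stable space $V$. Finitely many $\sigma_i\in\CS$ separate the elements of $V$. By \eqref{eq:smooth}, the functions $x\mapsto T(H_r(x)\sigma_i)$ are locally constant. Hence $T$ is Hecke-smooth.

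Every $f\in\CH$ defines a distribution by Proposition \ref{prop:L2}. It is Hecke-finite if $f$ is a joint eigenfunction. It is Hecke-smooth if $f\in\CS$, by \eqref{eq:smooth} applied to the transposes. The theorem now follows from Proposition \ref{prop:wf}, because a very stable bundle has no nonzero nilpotent covector.

\section{Proof of Proposition \ref{prop:L2}}\label{sec-L2}

Let $a:X\to\Bun$ and $b:Y\to\Bun$ be charts. It suffices to show that $\int a_*\varphi\cdot b_*\varphi'$ is finite for bounded, nonnegative, compactly supported $\varphi$ and $\varphi'$. We may assume that $X$ and $Y$ are affine, and that their canonical bundles and the pullbacks of $K_\Bun$ are trivial. On $W=X\times_\Bun Y$ we have
\begin{equation}\label{eq:KW}
K_W^2=K_X^2\otimes a^*K_\Bun^{-1}\otimes K_Y^2\otimes b^*K_\Bun^{-1}.
\end{equation}
Let $\omega$ be the resulting generator of $K_W^2$. By Tonelli's theorem, we must show that $|\omega|^{1/2}$ has finite mass over compact subsets of $X(F)\times Y(F)$.

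Choose a smooth variety $\overline W\supset W$, proper over $X\times Y$, whose boundary is a divisor with simple normal crossings. It is enough to prove the following lemma, since $|s|^{e}\,|ds/s|$ is integrable near $0$ for $e>0$.

\begin{lem}\label{lem:log}
Let $D$ be a component of the boundary. As a section of $K_{\overline W}(\log D)^2$, the form $\omega$ vanishes along $D$.
\end{lem}

\subsection{A chain of lattices}

Let $R$ be the completed strict henselization of the local ring of $D$. Denote its uniformizer by $s$, its fraction field by $L$, and its algebraically closed residue field by $\kappa$. The maps to $X$ and $Y$ give two $\PGL_n$-bundles on $C_R$ with an isomorphism over $C_L$.

The Brauer group of $C_R$ vanishes, and line bundles extend from $C_L$ to $C_R$. So we can represent the two bundles by vector bundles $\CE'\subset\CE$ that agree over $C_L$, with $\CE'\not\subset s\CE$. At the generic point of the special fiber, choose a basis $e_i$ of $\CE$ such that the $s^{\lambda_i}e_i$ form a basis of $\CE'$, where
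\[
N=\lambda_1\geq\cdots\geq\lambda_n=0.
\]
If $N=0$, then $\CE=\CE'$ and $\operatorname{Spec}R$ maps to $W$. This is impossible because $D$ lies in the boundary. Hence $N>0$.

For $0\leq j\leq N$, put $\CE_j=\CE\cap s^{j-N}\CE'$. These sheaves are reflexive on a regular surface, hence locally free. We have $\CE_0=\CE$, $\CE_N=\CE'$ and $s\CE_j\subset\CE_{j+1}\subset\CE_j$. The sheaves
\[
P_j=\CE_{j+1}/s\CE_j,\qquad Q_j=\CE_j/\CE_{j+1}
\]
are vector bundles on $C_\kappa$, since a quotient of two locally free sheaves has no section supported at a closed point. Put
\[
\fa_j=\ad\CE_j,\qquad \fd=\sum_{j=0}^N\fa_j,\qquad m=\sum_{j=0}^{N-1}\operatorname{rk}P_j\cdot\operatorname{rk}Q_j>0.
\]

\begin{lem}\label{lem:euler}
The sheaf $\fd/(\fa_0+\fa_N)$ has finite length. The Euler characteristics, measured in lengths over $R$, satisfy
\[
\chi(\fd/\fa_0)+\chi(\fd/\fa_N)=2(1-g)m.
\]
\end{lem}

\begin{proof}
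At the generic point of the special fiber, $\CE_j$ has the basis $s^{c_i(j)}e_i$ with $c_i(j)=\max(0,\lambda_i+j-N)$. The $(i,k)$ entries of $\fa_j$ have valuation at least $c_i(j)-c_k(j)$, and this bound is monotone in $j$. So $\fa_j\subset\fa_0+\fa_N$ at that point, which proves the first assertion.

Monotonicity also shows that the surjection
\[
\mathcal Hom(Q_j,P_j)\cong\fa_{j+1}/(\fa_j\cap\fa_{j+1})\longrightarrow\sum_{i\leq j+1}\fa_i\Big/\sum_{i\leq j}\fa_i
\]
is generically injective. Its source is a vector bundle on $C_\kappa$, so it is an isomorphism. Thus $\chi(\fd/\fa_0)=\sum_j\chi(\mathcal Hom(Q_j,P_j))$. Starting from the other end gives $\chi(\fd/\fa_N)=\sum_j\chi(\mathcal Hom(P_j,Q_j))$. The degrees cancel in the sum, and the Riemann-Roch theorem gives the formula.
\end{proof}

\subsection{The proof of Lemma \ref{lem:log}}

Cover $C$ by two affine open sets $U_1$ and $U_2$. On $U_i\times X$, lift the vector fields $v$ on $X$, linearly in $v$, to derivations $\nabla_{i,v}$ of the Azumaya algebra. The cocycle $c(v)=\nabla_{1,v}-\nabla_{2,v}$ represents the Kodaira-Spencer class. Define $\nabla'_{i,v'}$ and $c'(v')$ in the same way for $Y$.

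The tangent space of $W$ at our $L$-point is the space of quadruples
\[
(v,v',h_1,h_2),\qquad h_i\in\Gamma(U_{i,L},\ad\CE),\qquad h_1-h_2=c(v)-c'(v').
\]
A vector field $\partial$ on $W$ corresponds to its images $v$ and $v'$, together with the differences $h_i$ of the two resulting lifts of $\partial$. Let $\Lambda$ be the lattice on which $v$ and $v'$ are integral over $R$ and $h_i\in\Gamma(U_{i,R},\fd)$.

We claim that $\Lambda$ contains every vector field $\partial$ that is regular at $D$ and satisfies $\partial s\in sR$. Its images $v$ and $v'$ are integral. Locally on $C_R$, the bundle $\CE_j$ has a basis such that $\CE_{j+1}$ is obtained by multiplying some of the basis vectors by $s$. The lift of $\partial$ that kills this basis preserves both $\CE_j$ and $\CE_{j+1}$, because $\partial s\in sR$. Two lifts of $\partial$ to $\End(\CE_j)$ differ by a section of $\fa_j$. Passing along the chain, we find that $h_i$ is a section of $\sum_j\fa_j=\fd$. This proves the claim.

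It remains to evaluate $\omega$ on $\Lambda$. The map
\[
H^1(\fa_0)\oplus H^1(\fa_N)\longrightarrow H^1(\fd)
\]
is onto, since $H^2$ vanishes on $C_R$ and $\fd/(\fa_0+\fa_N)$ has finite length. The Kodaira-Spencer maps of $X$ and $Y$ are onto as well. So there is an exact sequence
\[
0\to H^0(\fd)\to\Lambda\to (T_X\otimes R)\oplus(T_Y\otimes R)\to H^1(\fd)\to0,
\]
and $\det\Lambda=\det T_X\otimes\det T_Y\otimes\det R\Gamma(\fd)$.

As lattices in one line over $L$, we have $\det R\Gamma(\fd)=s^{-\chi(\fd/\fa_j)}\det R\Gamma(\fa_j)$ for $j=0,N$. By \eqref{eq:KW} and Lemma \ref{lem:euler},
\[
\omega\big((\det\Lambda)^{\otimes2}\big)=s^{2(g-1)m}R.
\]
Since $\Lambda$ contains the logarithmic vector fields, $\omega$ vanishes along $D$ to order at least $2(g-1)m>0$. This proves Lemma \ref{lem:log} and Proposition \ref{prop:L2}.

\section{Proof of Proposition \ref{prop:major}}\label{sec-major}

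\subsection{The construction of $\Psi$}

\begin{lem}\label{lem:cover}
There are a chart $a_0:X_0\to\Bun$ and a smooth compactly supported section $\varphi_0\geq0$ such that every point of $\CU(F)$ is isomorphic to $a_0(y)$ for some $y$ with $\varphi_0(y)>0$.
\end{lem}

\begin{proof}
The group $H^2(C,\mu_n)$ is finite, so only finitely many Brauer classes occur. Fix an algebra $\mathcal A$ of degree $n$ in one of them. Every other algebra of degree $n$ in this class is $\End_{\mathcal A}(V)$, for a locally free $\mathcal A$-module $V$ of rank one.

If this algebra lies in $\CU$, we can twist $V$ by a line bundle so that its slopes lie in a fixed interval. Then $\mathcal Hom_{\mathcal A}(V,\mathcal A(D))$ is globally generated, for a fixed divisor $D$ of large degree. As $F$ is infinite, some section embeds $V$ in $\mathcal A(D)$, with bounded colength.

Hence there are a projective $F$-scheme $Q$, which is a finite union of Quot schemes, and a map $Q\to\Bun$ such that the image of $Q(F)$ contains $\CU(F)$. For each point of $Q(F)$, choose a chart $X$ through its image. The smooth map $Q\times_\Bun X\to Q$ is open on $F$-points. So a neighborhood of the point is covered by a compact subset of $X(F)$. Since $Q(F)$ is compact, finitely many charts suffice. Let $X_0$ be their disjoint union, and let $\varphi_0$ be positive on the compact subsets just found.
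\end{proof}

Put $\Psi=a_{0*}\varphi_0$. It is positive on $M(F)$, since $M\subset\CU$.

Call a point of a chart {\bf good} if Proposition \ref{prop:major} holds for all sequences supported in some neighborhood of it. By compactness, it suffices to prove that all points are good. The map $\varphi\mapsto\varphi'$ of Lemma \ref{lem:transfer} preserves both hypotheses of the proposition. So goodness depends only on the isomorphism class of the bundle $E$ at the point.

\subsection{The case of $E\in\CU(F)$}

By Lemma \ref{lem:cover}, we may assume that the point is $y\in X_0(F)$ with $\varphi_0(y)>0$. On a small compact neighborhood of $y$ inside $a_0^{-1}(\CU)$, the section $|\varphi_j|$ is at most a constant times $(\sup|\varphi_j|)\varphi_0$. Hence $E$ is good.

\subsection{The case of $E\notin\CU(F)$}

We use induction on the Harder-Narasimhan polygon, normalized to have total slope zero. Only finitely many polygons lie below a given one.

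Two consecutive slopes of $E$ differ by more than $2g-2$. Let $A\subset E$ be the corresponding step of the filtration, and let $B=E/A$. Then
\begin{equation}\label{eq:vanish}
H^1(\mathcal Hom(B,A))=0,\qquad H^0(\mathcal Hom(A,B))=0,
\end{equation}
and in particular $E\cong A\oplus B$.

Let $S$ be a chart, through $(A,B)$, of the stack of pairs of bundles modulo a common twist. Shrink $S$ so that the polygons of $A_s$ and $B_s$ lie below those of $A$ and $B$. The gap in slopes and \eqref{eq:vanish} then persist. Let $V\to S$ be the vector bundle with fibers $H^1(\mathcal Hom(A_s,B_s))$. It carries the extensions
\[
0\to B_s\to E_{s,\xi}\to A_s\to0,
\]
and the first vanishing in \eqref{eq:vanish} shows that the resulting map $a:V\to\Bun$ is a chart. The bundle $E$ is a point of the zero section.

For $\xi\neq0$, the polygon of $E_{s,\xi}$ lies below that of $E$ and differs from it. Indeed, a subbundle $A'\subset E_{s,\xi}$ gives the subsheaf $\operatorname{im}(A'\to A_s)\oplus(A'\cap B_s)$ of $A_s\oplus B_s$, with the same rank and degree. So the polygon of $E_{s,\xi}$ lies below that of $A_s\oplus B_s$. If they were equal, we could take $A'$ with the rank and degree of $A_s$. The only such subsheaf of $A_s\oplus B_s$ is $A_s$, so $A'$ would split the extension. By induction, all points with $\xi\neq0$ are good.

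Let $d$ and $\delta$ be the rank and degree of $\mathcal Hom(B,A)$. Then $V$ has rank $h=\delta+(g-1)d$. The filtration of $\ad E_{s,\xi}$ identifies $a^*K_\Bun$ with the pullback of a line bundle on $S$. After shrinking $S$, trivialize this line bundle, $K_S$ and $V$. This gives a positive section $\varphi^\natural$ of $\CL_a$.

For $t\in F^\times$, there is an isomorphism $E_{s,\xi}\cong E_{s,t\xi}$ that is $t$ on $B_s$ and the identity on $A_s$. It acts on $\mathcal Hom(A_s,B_s)$ by $t$ and on $\mathcal Hom(B_s,A_s)$ by $t^{-1}$. By the Riemann-Roch theorem, it acts on $K_\Bun$ by $t^{-2\delta}$. Hence pullback by $\xi\mapsto t\xi$ multiplies $\varphi^\natural$ by $|t|^{h-\delta}$, and
\begin{equation}\label{eq:scale}
a_*\big(u(s,\xi)\varphi^\natural\big)=|t|^{(g-1)d}\,a_*\big(u(s,t\xi)\varphi^\natural\big)
\end{equation}
for all nonnegative Borel functions $u$.

Fix $t$ with $|t|<1$, and let $\|\xi\|$ be the maximum of the absolute values of the coordinates. Let $|\varphi_j|=u_j\varphi^\natural$ be supported in $S_1\times\{\|\xi\|\leq1\}$, with $S_1$ compact. Cut the unit ball into shells and apply \eqref{eq:scale}. We get $a_*|\varphi_j|=a_*(u_j^\sharp\varphi^\natural)$, where
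\[
u_j^\sharp(s,\xi)=1_{|t|<\|\xi\|\leq1}\sum_{k\geq0}|t|^{k(g-1)d}\,u_j(s,t^k\xi).
\]
The series converges geometrically because $g\geq2$. So the $u_j^\sharp$ are uniformly bounded. Since $a^{-1}(\CU)$ is stable under scaling, they tend to zero uniformly on its compact subsets if the $u_j$ do. They are supported in a compact set of good points. Hence $E$ is good, and Proposition \ref{prop:major} follows.

\section{Proof of Proposition \ref{prop:spread}}\label{sec-spread}

The operator $(HH^t)^N$ is given by integration over chains
\[
E_0\supset E_1\subset E_2\supset\cdots\subset E_{2N},
\]
in which each inclusion is a point of $Z_r(x)$. For a geometric point $E$ of $\Bun$, let $\mathrm{Ch}_N(E)$ be the variety of chains with $E_{2N}=E$. It is a tower of Grassmannian bundles, hence smooth and irreducible.

\begin{lem}\label{lem:chain}
There is an $N$ such that, for every geometric point $E$ of $\CU$, the map $\mathrm{Ch}_N(E)\to\Bun$ given by $E_0$ is smooth on a dense open set.
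\end{lem}

\begin{proof}
Apply Lemma \ref{lem:cotangent} to the steps of a chain in turn, with $x$ fixed. A Higgs field on $E_0$ annihilates the tangent space of $\mathrm{Ch}_N(E)$ if and only if it is regular on every $E_j$. So the map is smooth at a chain if and only if no nonzero Higgs field is regular on all of its terms.

This condition is open, and it is preserved when the chain is prolonged. The bundles $E$ that admit such a chain of length $2N$ therefore form an increasing sequence of open substacks. As $\CU$ is of finite type, it suffices to find one such chain for each $E$.

Work on the formal disc at one geometric point over $x$, with coordinate $z$. Let $\Gamma$ be the connected graph of all lattices that occur in chains ending at $E$, and put $I=\bigcap_{\Lambda\in\Gamma}\ad\Lambda$. For each vertex $\Lambda$, the group $\mathrm{SL}(\Lambda)$ preserves $\Gamma$, hence $I$.

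Suppose that $I\neq0$. The irreducibility of $\mathfrak{sl}_n$ and Nakayama's lemma give $I=z^v\ad\Lambda$ for some $v$. Likewise $I=z^{v'}\ad\Lambda'$ for an adjacent vertex $\Lambda'$. Both $\ad\Lambda$ and $\ad\Lambda'$ are self-dual for the trace form. So $v=v'$ and $\ad\Lambda=\ad\Lambda'$, which is false. Thus $I=0$.

The space of Higgs fields on $E$ is finite-dimensional. So there are finitely many vertices such that no nonzero Higgs field is regular on all of them. A chain may retrace its steps, so a single chain visits all these vertices.
\end{proof}

Fix such an $N$, and put $A'_j=a_0^{-1}(A_j)\cap\operatorname{supp}\varphi_0$. Since $\Psi>0$ and $a_0$ is smooth, the measure of $A'_j$ in $X_0(F)$ tends to zero. Let $X_N$ be the variety of chains that start at a point of $X_0$, and let $a_N:X_N\to\Bun$ be the chart given by $E_{2N}$. By \eqref{eq:hecke-chart},
\[
B(1_{A_j}\Psi)=a_{N*}\,\mathrm{pr}^*(1_{A'_j}\varphi_0).
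\]
Use a partition of unity and Lemma \ref{lem:transfer}. The right side becomes a finite sum of terms $b_*\varphi'_j$, where $b:Y\to\Bun$ is a chart and
\[
\varphi'_j(y)=\int_{W_y}1_{A'_j}\,\chi',\qquad W=X_N\times_\Bun Y.
\]
Here $\chi'\geq0$ is smooth, compactly supported and independent of $j$. The $\varphi'_j$ are uniformly bounded and supported in one compact set. By Proposition \ref{prop:major}, it remains to show that they tend to zero uniformly on each compact set $Y_1\subset b^{-1}(\CU)(F)$.

Let $W^\flat$ be the closed subset where $W\to Y\times X_0$ is not smooth. We have $W_y=\mathrm{Ch}_N(b(y))\times_\Bun X_0$. By Lemma \ref{lem:chain}, the set $W^\flat$ is null in $W_y(F)$ for every $y\in Y_1$.

Choose continuous functions $\tau_k:W(F)\to[0,1]$, equal to $1$ near $W^\flat$, that decrease to its characteristic function. The continuous functions $y\mapsto\int_{W_y}\tau_k\chi'$ decrease to zero on $Y_1$. By Dini's theorem they do so uniformly. For fixed $k$, the section $(1-\tau_k)\chi'$ has compact support in the smooth locus, so its direct image on $Y(F)\times X_0(F)$ is a bounded density. Therefore
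\[
\sup_{Y_1}\varphi'_j\leq\varepsilon_k+C_k\operatorname{meas}(A'_j),\qquad\varepsilon_k\to0.
\]
Letting first $j$ and then $k$ tend to infinity proves Proposition \ref{prop:spread}.

\section{Proof of Proposition \ref{prop:kernel}}\label{sec-kernel}

We let $n$ Hecke points collide. The modification $E(-x_0)\subset E$ then recovers the identity operator. We use the following theorem of Harish-Chandra. Let $F'$ be a local field of characteristic zero, and let $\Theta$ be a smooth compactly supported function on $\fg=\mathfrak{gl}_n(F')$. If all regular semisimple orbital integrals of $\Theta$ vanish, then $\Theta(0)=0$. This follows from \cite[Theorem 3.1]{HC} in the $p$-adic case, and from his limit formula (\cite[Part I]{Var}) in the Archimedean case.

\subsection{A family of modifications}

Fix a point of $M(F)$, with Brauer class $\alpha$. Let $X$ be a chart, through this point, of the stack of $\alpha$-twisted vector bundles. Denote its family by $E_y$. The composite $a:X\to\Bun$ is a chart.

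Choose a closed point $x_0$ whose residue field $F'$ splits $\alpha$. Choose an \'etale neighborhood of $x_0$, defined over $F'$, on which $\alpha$ is split and which has a coordinate $z$ vanishing at $x_0$. Let $\Omega$ be a small neighborhood of $z^n$ among the monic polynomials of degree $n$ over $F'$. Each $c\in\Omega$ defines a divisor $D_c$ on $C$. Each $\xi\in\fg$ with characteristic polynomial $c(\xi)\in\Omega$ defines a torsion sheaf $T_\xi$ with divisor $D_{c(\xi)}$, on which $z$ acts by $\xi$. These families are algebraic after an \'etale base change, which we suppress.

Let $Q$ be the space of triples $(y,c,E'\subset E_y)$ such that $T=E_y/E'$ has divisor $D_c$. It is smooth, it is proper over $X\times\Omega$, and $E'$ defines a chart $p':Q\to\Bun$. The tangent spaces to the deformations of $E'$ with $E_y$ fixed, and of $E_y$ with $E'$ fixed, are $\Hom(E',T)$ and $\Ext^1(T,E_y)$.

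The product of their determinants is trivial, for two reasons. First, $dz$ and Serre duality identify $\Ext^1(T,E_y)$ with the dual of $\Hom(E_y,T)$. Second, the determinants of $\Hom(E_y,T)$ and $\Hom(E',T)$ differ by that of $R\Hom(T,T)$, which is trivial because this complex is given by $\ad z$ acting on $\End H^0(T)$. As in \eqref{eq:density}, we obtain
\begin{equation}\label{eq:Q}
|K_Q|\cong\CL_a\otimes p'^*|K_\Bun|^{1/2},
\end{equation}
induced by an algebraic isomorphism of the squares.

Let $\sigma$ be a smooth compactly supported section of $\CL_a$, and let $h$ be a smooth compactly supported function on $\Omega$. We claim that
\begin{equation}\label{eq:I}
\int_{Q(F)}h(c)\,\sigma(y)\,f(E')=0.
\end{equation}
The integral converges absolutely by Proposition \ref{prop:L2}. The locus where $D_c$ is not reduced is a null set. If $D_c$ is reduced, the fiber of $Q$ over $(y,c)$ is the variety of modifications that defines $\prod_{x\in D_c}H_1(x)$. It is proper and geometrically connected. So the isomorphism induced on it by \eqref{eq:Q} differs from the one defining this operator by a constant. The integral over the fiber is thus a multiple of $(\prod_{x\in D_c}H_1(x)f)(E_y)$, which vanishes for almost all $y$. This proves \eqref{eq:I}.

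\subsection{Orbital integrals}

Let $\widetilde Q\to Q$ be the $\GL_n(F')$-torsor of bases of $H^0(T)$. Its points are triples $(y,\xi,E_y\twoheadrightarrow T_\xi)$. The map
\[
(p',\xi):\widetilde Q\longrightarrow\Bun\times\fg
\]
is smooth. Indeed, the stack of surjections $E\twoheadrightarrow T_\xi$ is open in the vector bundle of extensions of $T_\xi$ by $E'$, and $X$ is a chart.

Fix a smooth compactly supported function $h_0$ on $\Omega$ that equals $1$ near $z^n$. Fix a smooth compactly supported function $\chi$ on $\widetilde Q(F)$ whose integral over each orbit above the support of $h_0\sigma$ is $1$. Let $\Theta(\xi)\,d\xi$ be the direct image on $\fg$ of $h_0\chi\sigma f(E')$ times the Haar measure on the orbits. By the last part of Lemma \ref{lem:transfer} and by Proposition \ref{prop:L2}, the function $\Theta$ is smooth and compactly supported. Its value at each $\xi$ is the integral over the corresponding fiber.

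By \eqref{eq:I}, we have $\int_\fg h(c(\xi))\Theta(\xi)\,d\xi=0$ for all $h$. Regular semisimple elements of $\fg$ with the same characteristic polynomial are conjugate. Hence all regular semisimple orbital integrals of $\Theta$ vanish, and $\Theta(0)=0$.

Over $\xi=0$ we have $E'=E_y(-x_0)$, which is the same $\PGL_n$-bundle as $E_y$. This fiber of $\widetilde Q$ is a $\GL_n(F')$-torsor over $X$, and its density is invariant because $d\xi$ is. Therefore
\[
0=\Theta(0)=\int_{X(F)}w\,\sigma\cdot a^*f,
\]
where $w$ is a positive smooth function independent of $\sigma$. As $\sigma$ is arbitrary, $f$ vanishes near the chosen point. This proves Proposition \ref{prop:kernel}.

\section{Proof of Proposition \ref{prop:wf}}\label{sec-wf}

Let $E_0\in M(F)$, and let $\theta_0$ be a Higgs field on $E_0$ that is not nilpotent. We show that $(E_0,\theta_0)\notin\wf(T)$.

\subsection{The choice of the Hecke operator}

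Take a geometric point of $C$ at which $\theta_0$ is not nilpotent and has the largest possible number of distinct eigenvalues. A local coordinate makes the eigenvalues elements of $\overline F$. Their convex hull in $\overline F\otimes_{\mathbb Q}\mathbb R$ has a vertex $\alpha\neq0$. Let $r$ be its multiplicity. Since $\theta_0$ is traceless, $r<n$. We have the following property:
\begin{equation}\label{eq:vertex}
\text{any $r$ of the eigenvalues whose sum is $r\alpha$ are all equal to $\alpha$.}
\end{equation}

Let $F'$ be a finite extension over which the point and the eigenvalues are defined. The distinct eigenvalues vary analytically on $C(F')$ near this point. The conditions $\alpha\neq0$ and \eqref{eq:vertex} are open. After moving the point slightly, we may therefore assume that it is a point $x_0\in S_{F'}(F)$.

Let $\ell_0\subset E_{0,x_0}$ be the sum of the generalized eigenspaces for the eigenvalues other than $\alpha$. It defines a modification $E_{1,0}\subset E_0$, on which $\theta_0$ is regular. We write $H(x)=H_r(x)$.

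\subsection{An oscillating test function}

Let $D$ be the variety of triples $(x,E\supset E_1)$, with $x\in S_{F'}$, $E\in M$ and $(E_1\subset E)\in Z_r(x)$. The bundle $E_1$ defines a chart $a:D\to\Bun$. Put $z_0=(x_0,E_0\supset E_{1,0})$.

Choose coordinates $y$ on $M(F)$ near $E_0$. For $\eta$ near $\theta_0$, let $\Phi_\eta$ be the function $\langle\eta,y(E)\rangle$ on $D$. Let $\beta\geq0$ be a smooth section of $\CL_a$, positive at $z_0$ and with small compact support. Put
\[
v=\beta\cdot\psi_F(t\Phi_\eta).
\]
Restricting $v$ to the fiber over $x$ and dividing by $dx$ gives a locally constant family $u_x\in\CS$, with $\int u_x\,dx=a_*v$.

By Lemma \ref{lem:cotangent}(2), the restriction of $d\Phi_{\theta_0}$ to $T_{D/\Bun}$ at $z_0$ is the pullback of $\pm r\alpha$, which is nonzero. By Lemma \ref{lem:phase}, we have $\int u_x\,dx=0$ if the support of $\beta$ is small, $\eta$ is near $\theta_0$ and $|t|$ is large. Since $T$ is Hecke-smooth, we may also assume that $T\circ H(x)$ is constant on the support of $\beta$. Hence
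\begin{equation}\label{eq:killed}
T\Big(\int H(x)u_x\,dx\Big)=(T\circ H(x_0))\Big(\int u_x\,dx\Big)=0.
\end{equation}

By \eqref{eq:hecke-chart}, the argument of $T$ on the left is the direct image of $v$ from the variety $D_2$ of chains $(x,E\supset E_1\subset E_2)$, under the chart given by $E_2$. We now compute it.

\subsection{The critical points}

Consider a point of $D_2$ over $z_0$ at which $d\Phi_{\theta_0}$ vanishes on $T_{D_2/\Bun}$. By Lemma \ref{lem:cotangent}(1), the field $\theta_0$ is regular on $E_2$. By Lemma \ref{lem:cotangent}(2), the derivative in $x$ vanishes only if
\[
\tr(\theta_0(x_0)\mid E_2/E_{1,0})=\tr(\theta_0(x_0)\mid E_0/E_{1,0})=r\alpha .
\]
The operator $\theta_0(x_0)$ has the same characteristic polynomial on $E_{1,0}(x_0)/E_{1,0}$ as on $E_{0,x_0}$. By \eqref{eq:vertex}, both $E_2/E_{1,0}$ and $E_0/E_{1,0}$ are its generalized $\alpha$-eigenspace. So $E_2=E_0$, and the only critical point over $z_0$ is
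\[
z_1=(x_0,E_0\supset E_{1,0}\subset E_0).
\]

Let $O$ be a small compact open neighborhood of $z_1$. Since $D_2\to D$ is proper, we can shrink the support of $\beta$ and the range of $\eta$ so that there is no critical point outside $O$. By Lemma \ref{lem:phase}, the complement of $O$ contributes zero for large $|t|$.

\subsection{The contribution of $z_1$}

On $O$ we use coordinates $(y,x,w',w)$. Here $y$ is the coordinate of $E_2$, the variable $w'$ describes $E_1\subset E_2$, and $w$ describes $E\supset E_1$. We arrange that $w=0$ means $E=E_2$. Then
\[
\Phi_\eta=\langle\eta,y\rangle+\langle w,G\rangle
\]
for an analytic vector-valued function $G=G(\eta,y,x,w',w)$.

By Lemma \ref{lem:cotangent}(1), the value of $G$ at $w=0$ is the block in $\Hom(\ell,E_x/\ell)$ of the Higgs field $\eta$ at $x$. It vanishes at $(\theta_0,z_1)$. Its derivative in $w'$ at that point is the commutator with $\theta_0(x_0)$ on $\Hom(\ell_0,E_{0,x_0}/\ell_0)$. This is invertible, because the spectra on $\ell_0$ and on the quotient are disjoint. So we may choose $O$ and the range of $\eta$ such that $G$ replaces $w'$ as a coordinate.

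The contribution of $O$ is then
\[
\psi_F(t\langle\eta,y\rangle)\iiint A(\eta,y,x,G,w)\,\psi_F(t\langle w,G\rangle)\,dG\,dw\,dx,
\]
where $A\geq0$ is smooth, compactly supported and independent of $t$, and is positive at the point given by $(\theta_0,z_1)$. We use self-dual measures in $G$ and $w$, and put $e=\dim w$. For large $|t|$, Fourier inversion shows that this expression equals
\[
|t|^{-e}\rho(\eta,y)\,\psi_F(t\langle\eta,y\rangle),\qquad\rho(\eta,y)=\int A(\eta,y,x,0,0)\,dx .
\]
The function $\rho$ is smooth and compactly supported, and $\rho(\theta_0,E_0)>0$. It is independent of $\eta$ for $\eta$ close enough to $\theta_0$.

Now \eqref{eq:killed} says that $T(\rho\cdot\psi_F(t\langle\eta,\cdot\rangle))=0$ for all $\eta$ near $\theta_0$ and all large $|t|$. Hence $(E_0,\theta_0)\notin\wf(T)$. This proves Proposition \ref{prop:wf}, and completes the proof of Theorems \ref{thm:compact} and \ref{thm:wf}.

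\end{document}
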